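# Shermer's conjecture: ⌊(n+h)/3⌋ vertex guards suffice for polygons with holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every polygon with $n$ vertices and $h$ holes can be guarded from at most $\lfloor (n+h)/3\rfloor$ of its vertices. Shermer conjectured this in the 1980s. It was previously known for $h\le 1$, and for guards that need not stand at vertices.

## 1. Introduction

A *polygon with $h$ holes* is a closed connected plane region $P$ bounded by $h+1$ pairwise disjoint simple closed polygonal curves. We write $n$ for its total number of vertices. A point $p$ *sees* $q$ if the segment $pq$ lies in $P$. A set of *vertex guards* is a set of vertices that together see all of $P$.

**Previous results.**

- For $h=0$, Chvátal [6] proved that $\lfloor n/3\rfloor$ vertex guards suffice.
- O'Rourke proved that $\lfloor (n+2h)/3\rfloor$ vertex guards always suffice [9, Ch. 5]. For $h>n/4$, one can instead use the bound $\lfloor n/2\rfloor$ for plane triangulations, due to Bose, Shermer, Toussaint and Zhu [5].
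- For every $h$, Shermer constructed polygons that need $\lfloor (n+h)/3\rfloor$ guards, and he conjectured that this many vertex guards always suffice. He and Aggarwal proved the case $h=1$. See [1], [9, Ch. 5] and [10].
- Hoffmann, Kaufmann and Kriegel [8], and Bjorling-Sachs and Souvaine [4], proved the bound $\lfloor (n+h)/3\rfloor$ for guards placed anywhere in $P$.
- Alipour [3] showed that $\lfloor (n+h)/3\rfloor$ vertices suffice to see all vertices and the outer boundary.

To our knowledge, the conjecture has remained open for every $h\ge2$. We prove it.

**Theorem 1.** *Every polygon with $n$ vertices and $h$ holes has a set of at most $\lfloor (n+h)/3\rfloor$ vertex guards.*

By Shermer's examples, the bound is attained for every $h$.

**Method.** Lemma 2 below resembles the Splitting Lemma of Aichholzer et al. [2], which was devised for modems in monotone polygons. There, edges are prolonged past a cut, so that a piece absorbs an extra triangle and the cut costs fewer vertices. The recursion also restricts where the guards of each piece may stand, so that they remain valid in the original polygon. We use the following cut.

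**Lemma 2 (splitting).** *Let $J=axx'$ be a triangle. Let $C$ and $C'$ be convex polygons attached to the outside of $J$ along the sides $ax$ and $ax'$. Suppose that*

- *the angles of $C$ and $J$ at $x$ sum to at most $\pi$;*
- *the angles of $C'$ and $J$ at $x'$ sum to at most $\pi$;*
- *the three angles at $a$ sum to at most $2\pi$.*

*If $C,J,C'\subseteq P$, then any vertex of $C$ and any vertex of $C'$ together see $J$.*

*Proof.* Two convex polygons glued along a side have a convex union if the angle sums at both ends of that side are at most $\pi$. So if the angles of $C$ and $J$ at $a$ sum to at most $\pi$, then $C\cup J$ is convex. Otherwise, prolong the other side of $C$ at $a$ beyond $a$ until it meets $xx'$ at a point $q$. Then both $C\cup axq$ and $C'\cup aqx'$ are convex. ∎

Deleting a triangle that joins a vertex to an edge of another boundary curve raises $n$ by one and lowers $h$ by one. Lemma 2 recovers the deleted triangle, provided there are guards on $C$ and $C'$. We strengthen the induction so that it can demand such guards. A counting argument then shows that some reduction is always available.

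Several ingredients have earlier sources. For three triangles, Lemma 2 corresponds to the "c-triplets" in Shermer's proof for one hole [9]. Trading one hole for one vertex appears in [3, 4]. The observation in Section 5 that a vertex needs at most two diagonals of a convex partition is due to Hertel and Mehlhorn [7].

## 2. A stronger statement

Let $V$ be the vertex set of $P$. We may assume that no three points of $V$ are collinear. Indeed, take generic perturbations $P_k\to P$, and pass to a subsequence on which the guards have the same indices. Each interior point of $P$ is seen in infinitely many $P_k$ by the guard with some fixed index. The limiting segment lies in $P$. The set seen by finitely many guards is closed, so the limiting guards see all of $P$.

### Regions

A *region* $R$ is the union of a nonempty set of triangles that lie in $P$, have corners in $V$, have disjoint interiors, and have a connected dual graph. Here two triangles are adjacent if they share a side. Any such set is a *triangulation* of $R$. Shared sides are *diagonals*, and the other sides are *boundary edges*.

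We regard $R$ as the surface obtained by gluing its triangles along the diagonals. Thus a *vertex* of $R$ corresponds to a maximal *fan* of consecutive triangles around a point of $V$. Several vertices may have the same location. Since $V\subseteq\partial P$, every fan is a linear sequence with total angle less than $2\pi$.

The surface has genus zero. Its boundary consists of $h(R)+1$ *boundary cycles*, where $h(R)$ is the cycle rank of the dual graph. A diagonal separates $R$ if and only if its ends lie on the same boundary cycle. The vertices, the boundary cycles and the number of triangles do not depend on the triangulation.

A triangle with no boundary edge is *inner*. A triangle with exactly one is a *side triangle*; that edge is its *base*, and the opposite vertex is its *apex*. A triangle with exactly two is an *ear*, and their common vertex is its *tip*. We use two facts throughout.

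- **(D1)** Deleting an ear removes its tip and leaves $h(R)$ unchanged.
- **(D2)** Deleting a side triangle splits its apex into two vertices. If the apex and the base lie on different boundary cycles, one region remains and $h(R)$ drops by one. Otherwise two regions remain, and their values of $h$ sum to $h(R)$.

### Instances

An *instance* $I$ is a region $R$ together with:

- a set of *free* vertices;
- a set of *marked* boundary edges;
- at most one *anchor*, which is a triangle of some triangulation of $R$ that has a boundary edge and has a vertex at which the angle of $R$ is less than $\pi$.

A triangulation is *admissible* if it contains the anchor, when there is one. A side triangle is *plain* if its base is unmarked.

Given $G\subseteq V$, call the points of $G$ and the locations of the free vertices *guards*. The set $G$ is a *solution* if

1. the guards see all of $R$, with visibility taken in $P$;
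2. every marked edge has a guard at an endpoint;
3. the anchor, if any, has a guard at a vertex.

The *weight* of $I$ is
$$\Psi(I)=\#\{\text{non-free vertices}\}+\#\{\text{marked edges}\}+h(R).$$

**Theorem 3.** *Every instance $I$ has a solution of size at most $\Psi(I)/3$.*

Theorem 1 is the case $R=P$ with no free vertices, marks or anchor.

For the rest of the paper, let $I$ be a counterexample with the fewest triangles and, subject to that, the smallest weight. Write $R$ for its region and $\Psi=\Psi(I)$. "By induction" refers to this minimality.

A subregion made of triangles of an admissible triangulation inherits the free vertices, marks and anchor that it contains. All copies of a free vertex are free. New boundary edges are unmarked unless we say otherwise. An inherited anchor is still a valid anchor, because its boundary edge persists and angles can only decrease.

To *buy* a vertex means to put it in the solution and declare it free. A deleted triangle with a guard at a vertex is seen, and it satisfies condition 3 if it was the anchor.

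## 3. First reductions

**Lemma 4.** *In every admissible triangulation of $R$:*

*(a) There are at least two triangles, and no diagonal separates $R$. Hence there are no ears, and every diagonal joins two different boundary cycles.*

*(b) No vertex is free.*

*(c) No two marked edges share a vertex. No endpoint of a marked edge is the apex of a plain side triangle.*

*Proof.* (a) Suppose $R$ is a single triangle. If no vertex is free, one guard suffices for at most two marks, and two guards suffice for three marks. If a vertex is free, no further guard is needed unless the opposite side is marked and has two non-free ends. In that case $\Psi\ge3$ and one guard suffices. So $I$ is not a counterexample.

Now suppose a diagonal $e$ separates $I$ into instances $I_1,I_2$, with weights $\Psi_1,\Psi_2$. Let $k\le2$ be the number of non-free ends of $e$, so that $\Psi_1+\Psi_2=\Psi+k$. Let $r_i\in\{0,1,2\}$ be the residue of $\Psi_i$ modulo 3.

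- If $r_1+r_2\ge k$, solve both parts by induction. This uses at most $(\Psi+k-r_1-r_2)/3$ guards.
- If $r_1=r_2=0$ and $k\ge1$, buy a non-free end of $e$, making it free in both parts. This uses at most $1+(\Psi_1/3-1)+(\Psi_2/3-1)$ guards.
- Otherwise $k=2$ and, say, $r_1=0$ and $r_2=1$. Mark $e$ in $I_2$ and solve that instance with at most $(\Psi_2-1)/3$ guards. One end of $e$ now carries a guard. Declare it free in $I_1$, and solve $I_1$ with at most $\Psi_1/3-1$ guards.

In each case the total is at most $\Psi/3$, a contradiction.

(b) Let $v$ be free. Delete the first triangle of its fan, which is a side triangle whose base contains $v$. By (D2) the weight does not increase. The vertex $v$ takes care of the deleted triangle and of any mark on its base, so induction solves $I$.

(c) Buy the vertex in question. In the first case, erase both marks. In the second case, erase the mark and delete the plain side triangle, which lowers $h$ by one and creates only a free vertex. In both cases the weight drops by 3 at the cost of one guard. ∎

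**Lemma 5.** *Let $S,S'$ be distinct plain side triangles with the same apex $a$ in an admissible triangulation. Then they are not adjacent, and deleting them leaves exactly two regions $M$ and $O$. The part of the fan of $a$ between $S$ and $S'$ lies in $M$, and the two outer parts of the fan lie in $O$. Moreover,*
$$\Psi(M)=w+1,\qquad \Psi(O)=\Psi-w,\qquad\text{for some } w\equiv0\pmod 3 .$$

*Proof.* Buy $a$ and delete $S$. The weight becomes $\Psi-2$.

If $S'$ was adjacent to $S$, it is now an ear with a non-free tip, and deleting it gives weight $\Psi-3$. If $S'$ was not adjacent to $S$ and deleting it leaves one region, the weight is again $\Psi-3$. In both cases induction solves $I$.

So $S$ and $S'$ are not adjacent, and two regions remain. Deleting either triangle alone leaves one region, so each of $S,S'$ has a neighbour in each of the two regions. This gives the statement about the fan.

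With the copies of $a$ free, the weights of $M$ and $O$ are $w$ and $\Psi-2-w$ for some $w$. If $3\nmid w$, then $I$ has a solution of size at most
$$1+\frac{w-1}{3}+\frac{\Psi-2-w}{3}=\frac{\Psi}{3}.$$
Hence $3\mid w$. The stated weights count the copies of $a$ as non-free; there is one copy in $M$ and there are two in $O$. ∎

## 4. Wedges and frames

A *wedge* in an admissible triangulation is one of the following.

- A *simple wedge* is a plain side triangle $axx'$ with apex $a$.
- A *composite wedge* is a set $S\cup M\cup S'$ as in Lemma 5. We write $S=axy$ and $S'=ax'y'$, where $ay$ and $ay'$ border $M$. The vertices $y,y'$ are its *shoulders*.

In both cases $a$ is the *apex*, and $x,x'$ are the *feet*. These three vertices are the *corners*. The diagonals $ax$ and $ax'$ are the *ports*. The triangle of the wedge that contains a port is the *flank* at that port. A simple wedge is its own flank at both ports.

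A wedge $L$ is attached to the other triangles only along its two ports. This has two consequences.

- **(W1)** A vertex of $L$ that is not a corner has its whole fan in $L$. The fan of a foot has just one triangle in $L$, namely the flank, and that triangle is at an end of the fan. The fan of the apex meets $L$ in an interval that contains neither end of the fan.
- **(W2)** The two feet lie on the same boundary cycle. To see this, walk along the boundary from $x$, starting with the base of its flank. By (W1), the walk stays in $L$ until it reaches a corner, and that corner can only be $x'$.

A *frame* is an admissible triangulation with a family of wedges such that no two of the wedges share a triangle and every plain side triangle lies in one of them. The *faces* of the frame are these wedges and the remaining triangles. A *node* is a corner of a face. A *link* is a diagonal between two different faces.

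Frames exist, since we can take all simple wedges. **Fix a frame with the fewest faces**, minimising over all admissible triangulations. From now on, wedges belong to this frame unless we are constructing a new one.

**Lemma 6.** *Every face is a wedge or an inner triangle. Every node is the apex of exactly one wedge and a foot of exactly two.*

*Proof.* Suppose two wedges have the same apex. Apply Lemma 5 to their two outermost flanks in the fan of that apex. The ports of the resulting wedge are links, so it is a union of faces. It contains both given wedges, so we obtain a frame with fewer faces. Hence all apexes are distinct.

Let there be $N$ nodes, $\omega$ wedges, and $m$ faces that are side triangles with a marked base. The fan of a node has two end triangles. By (W1), each is either one of these $m$ faces or a flank of a wedge that has the node as a foot. Conversely, each of these $\omega+m$ faces supplies exactly two such fan ends. Thus $N=\omega+m$.

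By Lemma 4(c), the $m$ marked bases have $2m$ distinct endpoints, and none of these is the apex of a wedge. So $\omega\le N-2m$. It follows that $m=0$ and $\omega=N$, which proves the lemma. ∎

In particular, the anchor, if there is one, lies in a wedge.

**Lemma 7.** *Let $L$ be a wedge with apex $a$. Let $S=axy$ be its flank at the port $ax$, and let $T$ be the triangle on the other side of $ax$.*

*(a) If $T$ lies in a wedge, then $T$ is a flank with apex $x$, and $S\cup T$ is not convex.*

*(b) If $T$ is an inner face and $S$ is not the anchor, then $S\cup T$ is not convex.*

*Proof.* (a) The link $ax$ is a port of the wedge containing $T$. By Lemma 6 the apex of that wedge is not $a$, so it is $x$. Write $T=xas$, with base $as$.

Suppose $S\cup T$ is convex. Delete $S$, which leaves the weight unchanged. Now $T$ is an ear; delete it too, which lowers the weight by one. Mark the new boundary edge $ay$ if $S$ is the anchor, and mark $xs$ otherwise. The weight is $\Psi$ again. A guard on the marked edge sees $S\cup T$, so induction solves $I$, a contradiction.

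(b) Write $T=axd$, and let $L_d$ be the wedge with apex $d$. Suppose $S\cup T$ is convex. Flip its diagonal, replacing $S$ and $T$ by
$$S_1=dxy,\qquad T_1=dya .$$
The new triangulation is admissible, and $S_1$ is a plain side triangle with apex $d$. There are two possible orders in the fan of $d$.

*Case 1: $T_1$ lies between $S_1$ and $L_d$.* Apply Lemma 5 to $S_1$ and the flank of $L_d$ farthest from it. The ports of the resulting wedge are $dx$ and a port of $L_d$. Both are links of the old frame. So the new wedge covers exactly a union of old faces, which include $L$, $T$ and $L_d$. This gives a frame with fewer faces, a contradiction.

*Case 2: $S_1$ lies between $T_1$ and $L_d$.* Apply Lemma 5 to $S_1$ and the flank of $L_d$ nearest to it. The middle region $M$ is attached to the other triangles only along $dx$ and a port $df$ of $L_d$, where $f\ne x$. So $M$ is a union of old faces, and it contains none of $L,T,L_d$.

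Let $U$ be the set of old nodes in $M$ other than $d$. In the old frame:

- every face at a node of $U\setminus\{x,f\}$ lies in $M$;
- the only faces at $x$ outside $M$ are $L$ and $T$;
- the only face at $f$ outside $M$ is $L_d$.

Thus, for every $v\in U$, the wedge with apex $v$ lies in $M$. These $|U|$ wedges have $2|U|$ feet, counted with multiplicity.

However, $d$ is a foot of no wedge in $M$, because the ends of its fan lie outside $M$. Each of $x$ and $f$ is a foot of at most one wedge in $M$, because they are feet of $L$ and $L_d$ respectively. By Lemma 6 there are therefore at most $2|U|-2$ feet, a contradiction. ∎

## 5. Counting reflex angles

Start with the inner faces of the frame. As long as two of the current polygons share a link and have a convex union, erase that link and merge them. Call the resulting convex polygons *rooms*. From now on, "link" means a link that has not been erased. Every side of a room is a link.

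A *cell* is a room or a flank. Each link has a cell on either side. The link is *reflex at* an endpoint if the angles of these two cells there sum to more than $\pi$. By the construction of the rooms and Lemma 7, every link is reflex at some endpoint, except possibly a link between the anchor and a room.

*Assign* each link that has a reflex endpoint to one such endpoint. For a link between a wedge and a room, choose the foot whenever possible. Then:

> **(A)** If a port of a wedge is assigned to the apex, it is not reflex at the foot.

For a link between two flanks, (A) holds because a quadrilateral has at most one reflex angle.

The total angle at a node is less than $2\pi$. Hence any two links assigned to the same node border a common cell at that node, and at most two links are assigned to it. Call a node *empty* if no link is assigned to it, and *double* if two are. The cell between the two links of a double node is its *middle cell*. This is either a room or the simple wedge with that node as apex. In the latter case we call it a *double wedge*.

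A *slot* is a pair consisting of a room and one of its sides. The slot is *tight* if the side is assigned to a double node whose middle cell is that room. Otherwise it is *loose*. Define:

- $\lambda$, the number of loose slots;
- $\delta$, the number of double wedges;
- $u$, the number of unassigned links;
- $z$, the number of empty nodes.

**Lemma 8.** $\lambda=2\delta+2u-2z$.

*Proof.* Let there be $N$ nodes, $\ell$ links, and $\rho$ double nodes whose middle cell is a room. There are exactly $2\rho$ tight slots. There are $N$ wedges, each with two ports. Counting the two sides of every link gives
$$2\ell=2N+2\rho+\lambda .$$
Counting assigned links at their nodes gives
$$\ell-u=N+\rho+\delta-z .$$
Eliminating $\ell$ proves the lemma. ∎

Let $X$ be the set of locations of all nodes and of all shoulders of wedges. It contains the vertices of every cell. Call a point of $X$ *extreme* if it is a vertex of the convex hull of $X$. If a link is reflex at $v$, then $v$ lies in the interior of the convex hull of the two cells at that link. Therefore:

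> **(E)** A node at an extreme point is empty.

## 6. Applying the splitting lemma

Call a composite wedge *special* if it does not contain the anchor, its apex is not empty, and one of its shoulders is extreme. The next lemma is the only place where we create an anchor.

**Lemma 9.** *Let $L=S\cup M\cup S'$ be special, with $S=axy$, $S'=ax'y'$ and $y$ extreme. Let $w$ be as in Lemma 5, and let $C$ be the cell across $ax$. Then $ax$ is the only link assigned to $a$. Moreover, there is a set $G_0\subseteq V$ of size at most $w/3$ such that*

- *$G_0$ contains an endpoint of every marked edge of $L$;*
- *$G_0$ together with any one vertex of $C$ sees all of $L$.*

*Proof.* Some link is assigned to $a$. Its two cells lie outside $M$ and have total angle greater than $\pi$ at $a$. So the angle $\alpha$ of $M$ at $a$ is less than $\pi$.

We first find a triangle $A=ayv\subseteq M$ with $v$ in the closed triangle $ayy'$. Move a point $q$ from $a$ towards $y'$. Stop when the closed triangle $ayq$ first contains a point $v\in V\setminus\{a,y\}$; this happens at the latest when $q=y'$. The open triangle $ayq$ contains no point of $V$. A boundary edge of $M$ that met it would have to cross one of the boundary edges $ay,ay'$, or leave $a$ through the interior of the angle $\alpha$. Both are impossible. Hence $ayq\subseteq M$, and so $A=ayv\subseteq M$. Complete $A$ to a triangulation of $M$.

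Make $A$ the anchor of $M$. This is allowed because $M$ has no other anchor, $ay$ is a boundary edge of $M$, and $\alpha<\pi$. Also mark the edge $ay'$. The resulting instance has weight $w+2$, and $3\mid w$. By induction it has a solution $G_0$ of size at most $w/3$. This set sees $M$, meets every marked edge of $L$, and contains a vertex of $A$. It contains $a$ or $y'$, so it also sees $S'$. It remains to deal with $S$.

Since $y$ is extreme and $x,a,y'\in X$, we have
$$\angle xya+\angle ayv\ \le\ \angle xya+\angle ayy'\ <\ \pi. \tag{1}$$

Suppose $\angle xay+\alpha\le\pi$. Then $S\cup A$ is convex, so $G_0$ sees all of $L$. The rest $O$ of $R$ has weight $\Psi-w$ by Lemma 5. A solution of $O$ given by induction, together with $G_0$, solves $I$ with at most $\Psi/3$ guards. This is a contradiction.

So $\angle xay+\alpha>\pi$. The two cells of any link assigned to $a$ must therefore include $S$. Hence that link is $ax$. By (A), it is not reflex at $x$. Together with (1), this lets us apply Lemma 2 to the triangle $S$ and its neighbours $C$ and $A$. Thus $G_0$ and any vertex of $C$ together see $S$. ∎

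Call a port $ax$ of a wedge $L$ with apex $a$ *critical* in either of two cases:

1. $L$ is a double wedge, $L$ is not the anchor, and there is a wedge across its other port $ax'$.
2. $L$ is special and $ax$ is assigned to $a$.

**Lemma 10.** *The cell $C$ across a critical port $ax$ is a room. The other side of $C$ at $a$ also borders another room.*

*Proof.* **Step 1: removing $L$.** We construct an instance $I'$ with fewer triangles and a set $G_0\subseteq V$ with the following properties.

- $\Psi(I')+3|G_0|\le\Psi$.
- $I'$ contains $C$, and $ax$ is an unmarked boundary edge of $I'$.
- Any solution of $I'$ that contains a vertex of $C$, together with $G_0$, solves $I$.

In case 2, delete $L$ and take $G_0$ from Lemma 9.

In case 1, take $G_0=\varnothing$. By Lemma 7(a), the cell across $ax'$ is a flank $C'=x'as$ with base $as$. Delete $L$, then delete $C'$, which has become an ear, and mark $x's$. The weight is unchanged. The mark guarantees a guard at a vertex of $C'$. By (A), Lemma 2 applies to $L$ and its neighbours $C,C'$. This gives the third property.

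We record two facts about the deleted triangles.

> (i) The only deleted triangle in the fan of $x$ is the flank of $L$ at $ax$.
>
> (ii) A boundary cycle of $R$ that contains neither $a$ nor $x$ contains no vertex of a deleted triangle. It is therefore also a boundary cycle of $I'$.

In case 1 these hold because $s$ lies on the cycle of $a$, while $x$ and $x'$ are distinct vertices of another cycle. In case 2, fact (i) is part of (W1). For (ii), such a cycle contains no corner of $L$, by (W2). So by (W1) it lies either wholly in $L$ or wholly outside $L$. In case 2 we assert and use (ii) only for cycles that have a vertex on a triangle outside $L$.

It now suffices to show that, if the lemma fails, then $I'$ has a solution of size at most $\Psi(I')/3$ that contains a vertex of $C$. Let $a'$ be the copy of $a$ in $I'$ that belongs to $C$. Let $ao$ be the other side of $C$ at $a$.

**Step 2: $C$ is not a flank.** Suppose it is. By Lemma 7(a), its apex is $x$ and its base is $ao$. By (i), the side $xo$ is still a diagonal in $I'$. So $C$ is an ear of $I'$ with tip $a'$ and no marked edge. Delete $C$ and mark $xo$. The weight is unchanged, and induction gives the required solution.

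**Step 3: $ao$ is not a port.** We now know that $C$ is a room. Suppose there is a wedge across $ao$. Its apex cannot be $a$: the only wedge with apex $a$ is $L$, and $L$ lies on the other side of $C$ in the fan of $a$. So its flank at $ao$ is a plain side triangle $F=oat$, with apex $o$ and base $at$.

Retriangulate the convex polygon $C$ so that $oax$ is one of its triangles. This keeps the triangulation of $R$ admissible. Both $oa$ and $ox$ are diagonals of $R$. By Lemma 4(a), the boundary cycle of $o$ contains neither $a$ nor $x$. Since $o$ is a vertex of $C$, fact (ii) applies to this cycle. Hence in $I'$ the triangle $oa'x$ is a plain side triangle whose apex $o$ and base $a'x$ lie on different boundary cycles.

Perform three operations on $I'$.

1. Buy $o$.
2. Delete $oa'x$. This lowers $h$ by one and creates only a free vertex.
3. Delete $F$, which is now an ear with the non-free tip $a'$.

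Each operation lowers the weight by one. Both deleted triangles have the guard $o$ as a vertex. By induction, $I'$ has a solution of size at most $1+(\Psi(I')-3)/3$ that contains the vertex $o$ of $C$. This is the required solution. ∎

## 7. The contradiction

Let $\sigma$ be the number of special wedges. Let $\varepsilon=1$ if the anchor is a double wedge, and $\varepsilon=0$ otherwise.

**Lemma 11.** $\lambda\ge u+2(\delta-\varepsilon)+2\sigma$.

*Proof.* Each unassigned link lies between the anchor and a room, and gives one loose slot.

Now let $L$, with apex $a$, be a special wedge or a double wedge other than the anchor. Every link assigned to $a$ is a port of $L$; for special wedges this is Lemma 9. We allot two loose slots to $L$.

Suppose $L$ is a double wedge with a room across each port. Allot the two slots at its ports. They are loose because the middle cell of $a$ is $L$.

Otherwise $L$ has a critical port $ax$. By Lemma 10, the cell $C$ across it is a room, and the next side $ao$ of $C$ lies between two rooms. The link $ao$ is not assigned to $a$, so it is assigned to $o$. In particular, the slot $(C,ax)$ is loose. At least one of the two slots at $ao$ is also loose, because $o$ has at most one middle cell. Allot $(C,ax)$ and one loose slot at $ao$ to $L$.

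No slot has been counted twice. A slot at a port determines its wedge, and the unassigned links are ports of the wedge containing the anchor, which receives no allotment. An allotted slot at a link between two rooms determines $a$ as the endpoint to which that link is not assigned. By Lemma 6, it therefore determines $L$. ∎

Lemmas 8 and 11 give
$$2(z+\sigma)\le u+2\varepsilon. \tag{2}$$

Call a node *exposed* if it is empty or is the apex of a special wedge. There are exactly $z+\sigma$ exposed nodes. By (E) and the definition of a special wedge:

- a node at an extreme point is exposed;
- if a wedge does not contain the anchor and has an extreme shoulder, then its apex is exposed.

There are at least three extreme points. We distinguish two cases.

**Case 1: there is no anchor, or the anchor is not a simple wedge.** Then $\varepsilon=0$. Also $u\le1$, because a triangle of a composite wedge contains at most one port. By (2), no node is exposed. But at most two extreme points are shoulders of the wedge containing the anchor, if there is one. Any other extreme point gives an exposed node, a contradiction.

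**Case 2: the anchor is a simple wedge.** It has two ports, and both are assigned if $\varepsilon=1$. So $u+2\varepsilon\le2$, and by (2) at most one node is exposed.

The anchor has a vertex $c$ at which the angle of $R$ is less than $\pi$. This vertex is an empty node, so it is the only exposed node. No composite wedge contains the anchor. Hence every extreme point is the location of $c$ or of a shoulder of the wedge with apex $c$.

That wedge must therefore be composite, with flanks $cxy$ and $cx'y'$, and the convex hull of $X$ must be the triangle $cyy'$. The rays from $c$ to $x$, $y$ and $y'$ occur in this order within an angle smaller than $\pi$. So $x$ lies outside the triangle $cyy'$. This contradicts $x\in X$.

Both cases are impossible, so no counterexample exists. This proves Theorem 3, and with it Theorem 1. ∎
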